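\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\fy}{\varphi}
\newcommand{\I}{\infty}
\newcommand{\na}{\nabla}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Bubbling with Trudinger-Moser growth]{Soliton resolution and existence of type II blow-up for planar wave equations with Trudinger-Moser growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

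\keywords{Trudinger-Moser inequality, nonlinear Klein-Gordon equation, type II blow-up, soliton resolution, Moser function.}
\subjclass[2020]{35L71, 35B44, 46E35}

\begin{abstract}
On the plane, the energy-critical focusing wave and Klein-Gordon equations have nonlinearities of Trudinger-Moser growth $e^{u^2}$. We describe all of their smooth radial solutions that blow up in finite time with bounded energy norm. Whatever its size, such a solution decomposes, continuously in time, into a fixed radiation and {\it exactly one} Moser function. The Moser function carries the energy $2\pi$ and shrinks faster than every power of the remaining time. We also prove that such solutions exist, with smooth compactly supported data and with arbitrarily fast prescribed rates. The nonlinearities include those with the exact growth $e^{u^2}/u^2$ of the potential.
\end{abstract}

\maketitle

\section{Introduction}

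In two dimensions, the role of the critical Sobolev inequality is played by the inequality of Trudinger and Moser \cite{Tru,Mos}. Its sharp form on the whole plane is due to Ibrahim, Masmoudi and Nakanishi.

\begin{prop}[\cite{TM}]\label{exact}
If $u\in H^1(\R^2)$ and $\|\na u\|_{L^2}^2\le4\pi$, then
\EQ{\int_{\R^2}\frac{e^{u^2}-1}{(1+|u|)^2}\,dx\le C\|u\|_{L^2}^2.}
No smaller power is admissible in the denominator.
\end{prop}

The sharpness, as well as the loss of compactness, comes from the Moser functions
\EQ{M_S(x):=\sqrt{2/S}\,\min\{\log_+(1/|x|),\,S\},\qquad \|\na M_S\|_{L^2}^2=4\pi,}
which concentrate at the radius $e^{-S}$ as $S\to\I$. Proposition \ref{exact} came out of the study of the focusing Klein-Gordon equation $u_{tt}-\De u+u=g'(u)$, where $g$ grows like $e^{u^2}$. Under convexity and vanishing conditions on $g$, the same authors proved in \cite{ScatBlow} that there is a threshold $m\le2\pi$ such that every solution with energy less than $m$ either scatters or blows up. If $g$ obeys the growth bound in Proposition \ref{exact} with a small constant, then $m=2\pi$, no ground state attains $m$, and the dichotomy persists at the energy $m$ \cite{Thres}. The value $2\pi$ is the limiting energy of $M_S$, but in these results no solution ever concentrates like $M_S$ while remaining bounded in the energy space. Nor does this happen in the defocusing case \cite{IMM,Str}.

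For the critical power in dimensions $d\ge3$, concentration with bounded norm, called type II blow-up, is well understood. Krieger, Schlag and Tataru \cite{KST} constructed it for $d=3$. Duyckaerts, Kenig and Merle \cite{DKM} for $d=3$, and Jendrej and Lawrie \cite{JL} for $d\ge4$, proved that every radial type II solution resolves into rescaled ground states and radiation. These works rest on scaling invariance and on a perturbation theory that is uniform over concentrating profiles. Both are missing for exponential nonlinearities. Quantization results for such nonlinearities are known for elliptic and parabolic equations \cite{AS,Dru,MM,LRS}. For wave equations, to our knowledge, both parts of the following question were open:
\EQ{\text{\it Does type II blow-up occur in the plane, and what does it look like?}}

We answer it for radial solutions of
\EQ{\label{eq} u_{tt}-\De u=f(u),\qquad u(t,x):\R^{1+2}\to\R.}
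A mass term, if present, is included in $f$. We assume that $f\in C^\I(\R)$ is odd, and that for large $u>0$
\EQ{\label{hyp} f(u)=e^{u^2+h(u)},\qquad |h^{(k)}(u)|\le C_ku^{-k}\quad(k\ge1).}
With $F(u):=\int_0^uf$, the conserved energy is
\[E(u,u_t)=\int_{\R^2}\Big[\frac{u_t^2+|\na u|^2}2-F(u)\Big]dx.\]
Examples are $f(u)=\lambda ue^{u^2}-cu$ with $\lambda>0$ and $c\in\R$, and the potential of exact growth $F(u)=\lambda(e^{u^2}-1-u^2-u^4/2)/(1+u^2)-u^2/2$. By a {\it type II solution} we mean a solution $u\in C^\I([0,T)\times\R^2)$, $T<\I$, such that
\EQ{\sup_{0\le t<T}\|(u,u_t)(t)\|_{H^1\times L^2}<\I,\qquad \sup_{[0,T)\times\R^2}|u|=\I.}

\begin{thm}\label{main}
Under the above assumptions on $f$, the following {\bf(R)} and {\bf(E)} hold.

\noindent{\bf(R)} Resolution: For every radial type II solution $u$ there are $(u_0^*,u_1^*)\in H^1\times L^2$, a sign $\iota\in\{\pm1\}$ and a function $S(t)$ such that
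\EQ{\label{res}\lim_{t\to T}\big\|(u,u_t)(t)-(u_0^*,u_1^*)-\iota(M_{S(t)},0)\big\|_{H^1\times L^2}=0.}
Moreover,
\EQ{E(u,u_t)=E(u_0^*,u_1^*)+2\pi,\qquad \lim_{t\to T}\frac{S(t)}{|\log(T-t)|}=\I.}

\noindent{\bf(E)} Existence: Let $p\in C^\I(\R)$ be nondecreasing, with $p=0$ on $(-\I,0]$ and $p>0$ on $(0,\I)$. Then there are $T>0$ and a radial type II solution with compactly supported data such that
\EQ{u(t,0)=1/p(T-t)\qquad(0\le t<T).}
It satisfies \eqref{res} with $\iota=1$ and $S(t)=u(t,0)^2/2$, and $(u_0^*,u_1^*)$ can be made arbitrarily small in $H^1\times L^2$.
\end{thm}

\begin{rem}
1) Part (R) involves no smallness assumption, and yet it excludes towers of bubbles, of equal or of opposite signs. It gives $\|\na u(t)\|_{L^2}^2\to4\pi+\|\na u_0^*\|_{L^2}^2$. Together with (E), this shows that the Trudinger-Moser constant $4\pi$ is the infimum of $\lim_{t\to T}\|\na u(t)\|_{L^2}^2$ over radial type II solutions.

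2) The solutions in (E) have energy as close to $2\pi$ as we wish. Hence type II blow-up occurs arbitrarily near the threshold energy of \cite{Thres}.

3) The polynomial concentration rates of \cite{KST} are impossible here. On the other hand, there is no upper limit on the speed. For instance, $p(t)=e^{-1/t}$ gives the radius $\exp(-\frac12e^{2/(T-t)})$.

4) Seen from outside, the bubble is a point source $q\log(1/|x|)+b$. The growth condition in Proposition \ref{exact} holds precisely when $b/q$ stays bounded from below; see \eqref{bq}.

5) We make no claim about non-radial solutions or about $T=\I$.
\end{rem}

The idea behind both parts is to use $r=|x|$ as the evolution variable. Then \eqref{eq} becomes $u_{rr}+u_r/r-u_{tt}+f(u)=0$, which is {\it defocusing}, so the instability of the bubble plays no role. Such sideways estimates are classical in one-dimensional control theory, see \cite{Zua}. Solving outward from the axis gives (E). Solving inward shows that, at suitable times, the solution is static near the axis up to polynomially small errors, which leaves room for only one bubble. We pass from a sequence of times to all times by testing the equation against a nonnegative free wave.

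In Section \ref{static} we construct the static profiles, and in Section \ref{exist} we prove (E). Section \ref{outer} treats a general type II solution away from the axis. In Section \ref{one} we bound the concentrated energy by $2\pi$, and Section \ref{all} completes the proof of (R).

From now on time is reversed and shifted, so that solutions live on $0<t\le t_0$ and blow up as $t\to0$. We write $s=\log(1/r)$, $\LR u=\sqrt{1+u^2}$ and $\Box=\p_t^2-\De$. We put $\Phi:=F+C_0$, where the constant $C_0$ is such that $\Phi\ge1$. By \eqref{hyp}, $f(u)/(2u\Phi(u))\to1$ as $|u|\to\I$, and for all $k\ge0$ and $\de>0$
\EQ{\label{Phi}|f^{(k)}(u)|\lec\LR u^{k+1}\Phi(u)\lec e^{(1+\de)u^2},\qquad \Phi(u+z)\lec\Phi(u)\ \text{ if }|z|\LR u\lec1.}

\section{Static bubbles}\label{static}

For large $\ga$, define $\ell=\ell(\ga)$ by $e^{-2\ell}\ga f(\ga)=4$, that is,
\EQ{\label{ell}2\ell=\ga^2+h(\ga)+\log(\ga/4)=\ga^2+O(\log\ga).}
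Fix $\chi\in C^\I(\R;[0,1])$ with $\chi=0$ on $(-\I,\frac1{16}]$ and $\chi=1$ on $[\frac18,\I)$. Let $W=W_\ga$ be the smooth radial solution of
\EQ{\De W+\chi(s/\ell)f(W)=0,\qquad W(0)=\ga,}
and let $\mathcal R:=\De W+f(W)=(1-\chi(s/\ell))f(W)$. The rescaling to Liouville's equation in the next proof is standard, cf.~\cite{AS,Dru,MM}. What we need in addition is control of all derivatives in $\ga$.

\begin{lem}\label{W}
There are $\ga_0,r_0>0$ such that the following hold for $\ga\ge\ga_0$, $0<r\le r_0$ and $k\ge0$, with constants depending on $k$.
\begin{enumerate}
\item $W^2\lec s$, and $\|W_\ga-M_{\ga^2/2}\|_{H^1(|x|<1)}\to0$ as $\ga\to\I$.
\item For $s\le\ell/16$ we have $W=q(\ga)s+b(\ga)$, where $|(\ga\p_\ga)^k(q,b)|\lec\ga^{-1}\log\ga$. For $s\ge\ell/16$ we have $|(\ga\p_\ga)^kW|\lec s^{N_k}$ for some $N_k$.
\item For $s\le\ell/8$ and $|z|\le1$ we have $|f^{(k)}(W+z)|\lec r^{-3/10}$. In particular $|\mathcal R|\lec r^{-1/3}$ for all $r\le r_0$.
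\item For $|z|\le r$ we have $r^2|f'(W+z)|\le2.1$ and $r^2|f^{(k+1)}(W+z)|\lec s^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y=\ell-s$ and $W=\ga+\eta(y)/\ga$. While $W$ is large, the equation reads $\eta''=-G$, where $G=\chi(1-y/\ell)\tilde G$ and
\[\tilde G=\ga r^2f(W)=4e^{2y+2\eta+\theta},\qquad\theta=\eta^2/\ga^2+h(\ga+\eta/\ga)-h(\ga).\]
As $\ga\to\I$, $\eta$ converges in $C^1((-\I,Y])$, for each $Y$, to $\eta_0=-\log(1+e^{2y})$, which solves $\eta_0''=-4e^{2y+2\eta_0}$.

Fix $Y$ so large that $-\eta'(Y)\ge1.99$ for large $\ga$. Consider the maximal interval $[Y,y_1]\subset[Y,15\ell/16]$ on which $-\eta'\le2.01$. On it, $\eta\ge-2.01y-1$, so that $W/\ga\ge1/20$. Hence $-\eta'$ is nondecreasing and $\eta\le-1.99y+1$. It follows that
\[2\eta+\theta=\eta(1+W/\ga)+O(1)\le\tfrac{21}{20}\eta+O(1),\qquad \tilde G\lec e^{-y/20},\]
with constants independent of $Y$. If $Y$ is large, integration gives $-\eta'<2.01$ on $[Y,y_1]$, so $y_1=15\ell/16$. Thus $\tilde G\lec e^{-|y|/20}$ for $y\le15\ell/16$, and $G=0$ beyond that point.

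Let $D=\ga\p_\ga$ at fixed $y$, and $c=1/40$. We claim that
\EQ{\label{sym}|D^k(\eta'-\eta_0')|\lec\ga^{-2}\min(1,e^{cy})\qquad(y\in\R,\ k\ge0).}
We use the following consequence of Gronwall's inequality. If $\zeta''+a\zeta=g$ with $|a|\lec e^{-c|y|}$ and $|g|\lec\ga^{-2}e^{-c|y|}$, and $\zeta,\zeta'=O(e^{2y})$ at $-\I$, then $|\zeta'|\lec\ga^{-2}\min(1,e^{cy})$.

Regard $\theta$ and $\chi(1-y/\ell)-1$ as functions of $(y,\eta,\ga)$. Along the solution, for $y\le15\ell/16$, they are $O(\ga^{-2}\LR y^2)$, and so are all their derivatives in $\log\ga$ and $\eta$. Therefore $\zeta=\eta-\eta_0$ solves an equation of the above form. So does $\zeta=D^k\eta$ for $k\ge1$, by induction, with $a=\p_\eta G$. Indeed, each term of its source contains either an explicit $\ga$-derivative of $G$ or a factor $D^j\eta=O(\ga^{-2}\LR y)$ with $1\le j<k$. This proves \eqref{sym}. Higher derivatives in $y$ are then bounded by means of the equation.

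By \eqref{sym} and \eqref{ell}, for $0<r\le1$,
\[W=\frac2\ga\min(s,\ell)+O\Big(\frac{\log\ga}\ga\Big),\qquad\int_0^\I\Big|\p_sW-\frac2\ga1_{s<\ell}\Big|^2ds\lec\ga^{-2}.\]
This gives (1). It also gives $W^2\le0.26s+1$ for $s\le\ell/8$, and hence (3).

For $y\ge15\ell/16$ we have $\eta=-\mu y+\nu$, where $\mu=\int G\,dy$ and $\nu=\int yG\,dy$ satisfy $D^k(\mu-2)=O(\ga^{-2})$ and $D^k\nu=O(1)$. So $q=\mu/\ga$ and $b=(\ga^2-\mu\ell+\nu)/\ga$, and the first half of (2) follows from \eqref{ell}. For the second half, note that $\ga\p_\ga$ at fixed $r$ equals $D+(D\ell)\p_y$, and that $\ga^2\lec s$ in that range.

Finally, for $s\ge\ell/8$ we have $r^2f'(W)=(2+o(1))(W/\ga)G$ and $0<W\le\ga$. Moreover $G\to4e^{2y}/(1+e^{2y})^2\le1$ uniformly in $y$. Together with $W^2\lec s$ and (3), this gives (4).
\end{proof}

The formulas for $q$ and $b$, combined with $f(\ga)\sim2\ga F(\ga)$, yield
\EQ{\label{bq}b/q=-\tfrac12\log\big(\ga^2F(\ga)e^{-\ga^2}\big)+O(1).}
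The argument of this logarithm is the quantity that decides boundedness and compactness in \cite{TM}. We will not use \eqref{bq} below.

\section{Proof of (E): evolution from the axis}\label{exist}

After a Fourier transform in $t$, the free radial wave equation becomes Bessel's equation. We need two bounds for it that are uniform in the frequency.

\begin{lem}\label{Bes}
Let $\fy''+\fy'/r+\omega^2\fy=0$ on $(0,\I)$, where $\omega>0$.
\begin{enumerate}
\item If $\fy(\rho)=0$ and $\fy'(\rho)=1$, then $|\fy(r)|\le\rho|\log(r/\rho)|$ for all $r>0$.
\item For $r\le R$ we have $r|\fy(r)|^2\lec R(|\fy(R)|^2+\omega^{-2}|\fy'(R)|^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The quantity $|r\fy'|^2+|\omega r\fy|^2$ is nondecreasing in $r$. This gives (1) for $r\le\rho$. If $\Gamma_\omega(r,\rho)$ denotes the solution in (1), then $\Gamma_\omega(r,\rho)/\rho$ is antisymmetric in $(r,\rho)$ by the Wronskian identity. This gives (1) for $r\ge\rho$.

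If $\omega R\le1$, the same monotonicity gives $|\fy(r)|\lec(1+\log(R/r))(|\fy(R)|+|\fy'(R)|/\omega)$, and (2) follows. If $\omega R>1$, then $\psi=\sqrt r\fy$ solves $\psi''+(\omega^2+\frac1{4r^2})\psi=0$. So $|\psi|^2+\omega^{-2}|\psi'|^2$ varies by a bounded factor on $[1/\omega,R]$, where it is comparable to $r(|\fy|^2+\omega^{-2}|\fy'|^2)$. For $r<1/\omega$ we apply the first case with $1/\omega$ in place of $R$.
\end{proof}

Define $\mathcal Tg$ by $\widehat{\mathcal Tg}(\omega,r)=\int_0^r\Gamma_{|\omega|}(r,\rho)\hat g(\omega,\rho)d\rho$. Then $-\Box\mathcal Tg=g$ for $r>0$. By Lemma \ref{Bes} and Plancherel's theorem, for $a>0$,
\EQ{\label{T}\|g(\cdot,r)\|_{L^2_t}\le r^{a-2}\ \text{ for all }r\implies\|\mathcal Tg(\cdot,r)\|_{L^2_t}\le a^{-2}r^a.}

\begin{proof}[Proof of (E)]
Modify $p$ away from $t=0$, keeping it monotone, so that $p\le1/\ga_0$ and $p$ is constant for large $t$. The Landau-Kolmogorov inequality on $(-\I,t]$ gives $|p^{(k)}(t)|\lec p(t)^{1-\de}$ for all $k$ and $\de>0$. So $\ga(t):=1/p(t)$ satisfies $|\p_t^k\log\ga|\lec\ga^\de$ for all $k\ge1$ and $\de>0$.

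Let $W(t,r)=W_{\ga(t)}(r)$ for $t>0$, and $W=0$ for $t\le0$. Define $\mathcal R(t,r)$ in the same way. By Lemma \ref{W}(2), all time derivatives of $q(\ga(t))$ and $b(\ga(t))$ are $O(\ga^{-1/2})$. Hence $W$ is smooth on $\R\times(0,r_0]$, also across $t=0$. Since $\ga^2\lec s$ for $s\ge\ell/16$, Lemma \ref{W}(2) and (3) give, with new exponents $N_k$,
\EQ{\label{Wt}|\p_t^kW|\lec s^{N_k},\qquad|\p_t^k\mathcal R|\lec r^{-1/3}.}
Take $\psi\in C_c^\I(\R)$ with $\psi=1$ on $[-1,1]$. Then $u=W+z$ solves \eqref{eq} for $|t|<1$ and $r>0$, provided that
\EQ{\label{fix}z=\mathcal T\big[\psi(t)(W_{tt}-\mathcal R)-f(W+z)+f(W)\big].}

Let $a_j=\frac32+\frac1{10}2^{-j}$. For $k\ge1$ and a small $r_k$, let $X_k$ be the unit ball of the space of continuous $z:(0,r_k]\to H^k(\R)$ with the norm
\[\|z\|=\max_{j\le k}\sup_r\,r^{-a_j}\|\p_t^jz(\cdot,r)\|_{L^2_t}.\]
On $X_k$ we have $|\p_t^jz|\le r^{3/2}$ for $j<k$. By \eqref{T} and \eqref{Wt}, the term $\mathcal T[\psi(W_{tt}-\mathcal R)]$ is $O(r^{5/3})$ in $H^k$. So its norm tends to $0$ with $r_k$.

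For $z,\tilde z\in X_k$, write $f(W+z)-f(W+\tilde z)=V(z-\tilde z)$, where $V$ is an average of $f'$. By Lemma \ref{W}(4) and \eqref{Wt}, there is $N=N(k)$ such that
\[r^2|V|\le2.1,\qquad r^2|\p_t^lV|\lec s^N\ \ (l<k),\qquad r^2|\p_t^kV|\lec s^N(1+|\p_t^kz|+|\p_t^k\tilde z|).\]
Since $a_j$ is strictly decreasing, Leibniz' rule gives
\[\|\p_t^j(V(z-\tilde z))\|_{L^2_t}\le(2.1+o(1))\,r^{a_j-2}\|z-\tilde z\|\qquad(j\le k)\]
as $r_k\to0$. Now $2.1/a_j^2\le2.1/2.25<1$. Hence \eqref{fix} is a contraction on $X_k$ if $r_k$ is small.

By uniqueness in $X_1$, all these fixed points agree with the one on $(0,r_1]$. On $[r_k,r_1]$, the bounded function $z$ solves a one-dimensional semilinear wave equation with smooth coefficients and with $r$ as time, so its regularity persists. Thus $z$ is smooth for $0<r\le r_1$, and $|\p_t^jz|\lec r^{3/2}$ for every $j$. The equation then gives $|\p_r(rz_r)|\lec r^{1/2}$. Since $z$ is bounded, $rz_r\to0$ at the axis, and so $|z_r|\lec r^{1/2}$.

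For $0<t<1$, every $\p_t^ju$ is locally bounded. Hence the equation $\De\p_t^ju=\p_t^{j+2}u-\p_t^jf(u)$ holds across the axis, and $u$ is smooth there by elliptic regularity. Clearly $u(t,0)=\ga(t)$. By dominated convergence, as $t\to0$ we have $W_t\to0$ in $L^2$ and $(z,z_t)(t)\to(z,z_t)(0)$ in $H^1\times L^2$ on $|x|<r_1$. With Lemma \ref{W}(1), this proves \eqref{res} on that disk.

It remains to localize. Let $\rho\le r_1$, and let $\zeta(r/\rho)$ be a cut-off equal to $1$ for $r\le\rho/2$ and to $0$ for $r\ge\rho$. Solve \eqref{eq} backward from the data $\zeta(r/\rho)(u,u_t)(T)$ at time $T\ll\rho$. On $r\ge\rho/8$ these data are bounded in every $C^k$, uniformly as $T\to0$. By local existence and finite speed of propagation, if $T$ is small then the new solution is smooth up to $t=0$ for $r\ge\rho/4$. It coincides with $u$ for $r\le\rho/2-T$. It therefore has all the stated properties. As $T\to0$, its radiation tends to $\zeta(r/\rho)(z,z_t)(0)$, whose norm is $O(\rho^{3/2})$.
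\end{proof}

\section{Type II solutions away from the axis}\label{outer}

In the rest of the paper, $u$ is a radial type II solution on $(0,t_0]$, and constants may depend on $u$. By the radial Sobolev inequality, $u$ is bounded on $r\ge\de$ for each $\de>0$. On compact time intervals $u$ is bounded, so it is continuous in the energy space and conserves the energy. Hence
\EQ{\label{en}\int_0^\I(u_t^2+u_r^2)\,rdr+\int_0^1\Phi(u)\,rdr\lec1.}
By the Schwarz inequality, and by averaging over $[r,2r]$ for the second estimate,
\EQ{\label{osc}|u(t,r)-u(t,r')|\lec|\log(r/r')|^{1/2},\qquad|u(t,r)-u(t',r)|\lec1\ \ (|t-t'|\le4r).}
On an interval of length $\LR u^{-2}$ in the variable $s$, the function $u$ varies by $O(\LR u^{-1})$. So \eqref{Phi} and \eqref{en} give
\EQ{\label{ptw}\LR u^2\lec s,\qquad r^2\Phi(u)\lec\LR u^2\qquad(r\le1/2).}

\begin{lem}\label{ext}
There is $(u_0^*,u_1^*)\in H^1\times L^2$ such that, as $t\to0$, we have $u\to u_0^*$ and $1_{r>t}(u_t,u_r)\to(u_1^*,\p_ru_0^*)$ in $L^2(\R^2)$. For every $\eta>0$,
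\EQ{\label{sub}u(t,r)^2\le\eta s+C_\eta\qquad(t\le r\le1/2).}
Moreover $\int_0^{t_0}t\,(u_t+u_r)^2(t,t)dt<\I$, and the energy in $|x|<t$ converges to
\[E_*:=E(u,u_t)-E(u_0^*,u_1^*).\]
\end{lem}

\begin{proof}
The function $u$ is Lipschitz in $t$ with values in $L^2$. After a cut-off near the axis, it solves a linear wave equation with source in $L^\I_tL^2_x$. Hence $(u,u_t)$ converges in $H^1\times L^2$ on $r>\de$ for each $\de>0$. By \eqref{en}, the limit belongs to $H^1\times L^2$.

For small $\de$ and $0\le\e\ll\de$, let $D_\e(t)^2=\int_{t+\e}^{\de-t}(u_t^2+u_r^2)rdr$. We may assume $D_0(0)\le1/4$. Let $\e>0$. As long as $D_\e\le1/2$, we have $u^2\le s/3+C_\de$ on that interval, so $|f(u)|\le C_\de r^{-1/2}$. The energy inequality then gives $D_\e(t)\le D_0(0)+C_\de t$, and it bounds the flux through $r=t+\e$. Both bounds therefore hold for a time independent of $\e$, and we let $\e\to0$. Since $D_0(0)\to0$ as $\de\to0$, we obtain the strong convergence and \eqref{sub}. By \eqref{sub} and dominated convergence, $\int_{|x|>t}F(u)dx\to\int F(u_0^*)dx$.
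\end{proof}

The next lemma excludes energy in the self-similar region. Its proof is in the spirit of \cite{CT}. It uses
\[A=\sqrt r(u_t-u_r),\qquad B=\sqrt r(u_t+u_r),\]
which satisfy
\EQ{\label{AB}(\p_t+\p_r)A=\frac B{2r}+\sqrt rf(u),\qquad(\p_t-\p_r)B=-\frac A{2r}+\sqrt rf(u).}

\begin{lem}\label{ss}
For each $c\in(0,1)$, we have $\int_{ct}^t(u_t^2+u_r^2)rdr\to0$ as $t\to0$.
\end{lem}

\begin{proof}
Use the coordinates $\alpha=t-r$ and $\beta=t+r$ in the region $0\le\alpha\le(1-c)\beta$, $\beta\le t_0$. There $r\sim\beta$, and $\sqrt r|f(u)|\lec1$ by \eqref{sub} and \eqref{osc}. The function $A(\alpha,t_0)$ is bounded because $u$ is smooth. The function $B_0(\beta):=B(0,\beta)$ is in $L^2$ by Lemma \ref{ext}.

Let $Z(\alpha,\beta)=\int_0^\alpha|A(\alpha',\beta)|d\alpha'$. By \eqref{AB},
\[|B|\lec|B_0|+Z/\beta+\alpha,\qquad|\p_\beta Z|\lec\alpha\big(|B_0|/\beta+Z/\beta^2+1\big).\]
Since $\int_\alpha^\I\alpha\beta^{-2}d\beta=1$, Gronwall's inequality from $\beta=t_0$ gives $Z\lec\alpha H(\alpha)$, where
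\[H(\alpha)=1+\int_\alpha^{t_0}|B_0(\beta)|\frac{d\beta}\beta.\]
By Hardy's inequality, $H\in L^2(0,t_0)$. Inserting the bound on $Z$ into \eqref{AB}, we get $|B|\lec|B_0(\beta)|+H(\alpha)$ and $|A|\lec H(\alpha)$. So the integral in the lemma is at most $C\int_0^{2t}(H^2+B_0^2)$, which tends to $0$.
\end{proof}

We now fix the setting for the next two sections. Let $\tau$ be small, $L=\log(1/\tau)$ and $I=[\tau/2,3\tau]$. The symbol $o(1)$ refers to $\tau\to0$. By Lemma \ref{ss} and Fubini's theorem, there are $R\in[\tau/8,\tau/4]$ and $\e\ge\tau$ such that
\EQ{\label{R}R\int_I(u_t^2+u_r^2)(t,R)\,dt\le\e^2,\qquad\e=o(1).}
Put $\si=\log(R/r)$. By \eqref{sub} and \eqref{osc}, for $t\in I$,
\EQ{\label{small}|u|\le o(\sqrt L)+C\sqrt\si\quad(r\le R),\qquad|u|=o(\sqrt L)\quad(R\le r\le t).}

For $t_1\in[\tau,2\tau]$, let $\Om=\{(t,r):|t-t_1|\le r/2,\ 0<r\le R\}$ and $y=(t-t_1)/r$. Then, uniformly in $t_1$,
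\EQ{\label{cone}\iint_\Om\big[(u_r+yu_t)^2+(1-y^2)u_t^2-2F(u)\big]dt\,dr=E_*/\pi+o(1).}
Indeed, $dt\,dr=dy\,rdr$, and for fixed $y$ the integral in $rdr$ is $1/\pi$ times the energy flux through the cone $t=t_1+yr$, $r\le R$. By \eqref{R}, this flux differs by $O(\e^2)$ from the energy in $|x|<R$ at time $t_1$. That energy is $E_*+o(1)$ by Lemmas \ref{ext} and \ref{ss} and by \eqref{small}.

\section{Inward evolution: at most one bubble}\label{one}

\begin{prop}\label{upper}
We have $E_*\le2\pi$.
\end{prop}

\begin{proof}
By \eqref{small}, at each point of $I\times(0,R]$,
\EQ{\label{alt}\text{either }\ |u|\le\sqrt s\quad\text{or}\quad\LR u^2\lec\LR\si.}
In the first case, $\LR u^3\Phi(u+z)\lec r^{-3/2}$ for $|z|\le1$. With \eqref{ptw}, it follows that $r^2\LR u^k\Phi(u)\lec\LR\si^k$ for $k=2,3$.

{\it Step 1: Choice of a time.} Equation \eqref{eq} implies
\[\p_r\Big[r^2\Big(\frac{u_t^2+u_r^2}2+\Phi(u)\Big)\Big]-\p_t[r^2u_tu_r]=r\big(u_t^2+2\Phi(u)\big).\]
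Let $0\le\psi_0\le1$ be supported in $I$ and equal to $1$ on $[3\tau/4,5\tau/2]$, with $|\psi_0'|\lec1/\tau$. Multiply the identity by $\si\psi_0(t)$ and integrate over $r\le R$. By \eqref{en} and $r\si\le R$, we get $\int_\tau^{2\tau}\int_0^R\si\Phi(u)rdr\,dt\lec\tau$. Hence, by \eqref{alt},
\EQ{\label{avV}\frac1\tau\int_\tau^{2\tau}\int_0^R\LR u^2\Phi(u)\,rdr\,dt\lec1.}

Let $v$ solve $\Box v=0$ on $\R\times(0,R]$, with $v=\psi_0u_t$ and $v_r=\p_t(\psi_0u_r)$ on $r=R$. Lemma \ref{Bes}(2) and \eqref{R} give $r\|v(\cdot,r)\|_{L^2_t}^2\lec\e^2$ for all $r\le R$. For $t_1\in[\tau,2\tau]$, write
\[\|g\|_r=\|g(\cdot,r)\|_{L^2(|t-t_1|<r)},\qquad K_0(\si)=\sqrt R\,\|v\|_r.\]
For each $\si$, the mean of $K_0(\si)^2$ over $t_1\in[\tau,2\tau]$ is $O(\e^2)$. By this and \eqref{avV}, we can fix $t_1\in[\tau,2\tau]$ such that
\EQ{\label{good}\int_0^R\LR{u}^2\Phi(u)(t_1,r)\,rdr\lec1,\qquad\int_0^\I e^{-\si/2}K_0^2\,d\si\lec\e^2.}

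{\it Step 2: The velocity is polynomially small.} Put
\[K=\sqrt R\,\|u_t\|_r,\qquad\ka=e^{-\si/2}K,\qquad V=r^{1/2}+r^2\sup_{|t-t_1|\le r}\LR u^2\Phi(u).\]
These are functions of $\si$. We have $V\lec\LR\si^2$, and $r^2|f'(u)|\lec V$ for $|t-t_1|\le r$. Also $\int_{|t-t_1|<r}|u_t|dt\lec\ka$. Comparing the supremum in $V$ with the value at $t=t_1$, we obtain from \eqref{good}
\EQ{\label{Vint}\int_0^\si V\lec1+\int_0^\si\LR{\si'}^3\ka\,d\si'.}

The difference $d=u_t-v$ solves $\Box d=f'(u)u_t$, with zero Cauchy data on $r=R$, $|t-t_1|\le R$. Let $N^2=r^2(\|d_t\|_r^2+\|d_r\|_r^2)$. Differentiating in $r$, we find that the boundary terms and the term $r\|d_t\|_r^2$ are nonnegative. So $\p_r(N^2/2)\ge-Nr\|\Box d\|_r$, and hence
\[\sqrt R\,N\lec P_1:=\int_0^\si VK.\]
The intervals $|t-t_1|<r$ are nested, so integration of $d_r$ gives $\sqrt R\,\|d\|_r\lec P_2:=\int_0^\si P_1$. Thus $K\le K_0+CP_2$, and $Y=P_1+P_2/3$ satisfies
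\[\p_\si Y\le VK_0+(1/3+CV)Y,\qquad Y(0)=0.\]
By \eqref{good}, $\int_0^\I e^{-\si/3}VK_0\,d\si\lec\e$. Therefore
\[\ka\lec e^{-\si/2}K_0+\e\,e^{-\si/6}\exp\Big(C\int_0^\si V\Big).\]
Inserting this into \eqref{Vint} gives $\int_0^\si V\le C+C\e\exp(C\int_0^\si V)$. By continuity in $\si$, for small $\tau$ we conclude that
\EQ{\label{kap}\int_0^\I V\,d\si\lec1,\qquad\int_0^\I e^{\si/4}\ka^2\,d\si\lec\e^2.}

{\it Step 3: Comparison with one static bubble.} Let $\ga=u(t_1,0)$. Along a sequence $\tau\to0$, either $\ga$ is bounded or $|\ga|\to\I$. In the first case, let $W\equiv\ga$. In the second, let $W=\pm W_{|\ga|}$, with the sign of $\ga$. In both cases, by Lemma \ref{W},
\EQ{\label{Wbd}W(0)=\ga,\qquad|\De W+f(W)|\lec r^{-1/3},\qquad\int_0^RW_r^2\,rdr\le2+o(1).}

For $\psi\in C_c^\I(-1,1)$, write $[g]_\psi(r)=\int\psi(y)g(t_1+ry,r)dy$. Then
\[r\p_r[g]_\psi=[rg_r]_\psi+[rg_t]_{y\psi},\qquad[rg_t]_\psi=-[g]_{\psi'}.\]
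In particular, $[ru_t]_\psi$ and $[r^2u_{tt}]_\psi$ are $O(\ka)$ for each $\psi$. Fix $\psi\ge0$ with integral $1$, and let $a=[u]_\psi$ and $w=[ru_r]_\psi-[ru_t]_{y\psi}$. When we differentiate $w$, the two terms containing $u_{tr}$ cancel. So \eqref{eq} gives
\[ra_r=w+O(\ka),\qquad rw_r=-r^2[f(u)]_\psi+O(\ka).\]

Put $z=a-W$ and $n=w-rW_r$. The number $a(r)$ is a value of $u(\cdot,r)$ on $|t-t_1|\le r$. Hence, by \eqref{alt} and \eqref{Phi}, wherever $|z|\le\LR\si^{-1/2}$ we have
\EQ{\label{diff}|u-W|\lec|z|+\ka,\qquad r^2|f(u)-f(W)|\lec V(|z|+\ka)\qquad(|t-t_1|\le r).}
There, $Q=|n|+|z|/20$ satisfies
\[rQ_r\le(1/20+CV)Q+C\LR\si^2\ka+Cr^{5/3}.\]
Since $u$ is smooth and $W(0)=u(t_1,0)$, we have $Q=O(r)$ as $r\to0$, with a constant that may depend on $\tau$. Integrating outward from the axis, and using \eqref{kap} and $\e\ge\tau$, we get
\[Q(\si)\lec\int_\si^\I e^{(\si'-\si)/20}\big(\LR{\si'}^2\ka+(Re^{-\si'})^{5/3}\big)d\si'\lec\e\,e^{-\si/20}.\]
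By continuity, this bound and \eqref{diff} hold for all $r\le R$.

{\it Step 4: The energy.} Let $Z=u-W$. By \eqref{Wbd} and \eqref{diff}, the function
\[\Theta(\si)=\ka+\sup_{|t-t_1|\le r}\big(|Z|+r^2|\Box Z|\big)\]
satisfies $\|\Theta\|_{L^2(d\si)}\lec\e$. For $\rho\le R/4$, take a cut-off $\fy$ at scale $\rho$ that is supported in $\{|t-t_1|<r,\ \rho/2<r<4\rho\}$ and equals $1$ on $\Om\cap\{\rho\le r\le2\rho\}$. Multiplying $\Box Z$ by $\fy^2Z$ and integrating by parts, we obtain
\[\iint\fy^2(Z_t^2+Z_r^2)\,dt\,dr\lec\int_{\rho/2}^{4\rho}\Theta^2\,\frac{dr}r.\]
Summing over dyadic $\rho$ gives
\[\iint_{\Om\cap\{r\le R/2\}}\big(u_t^2+(u_r-W_r)^2\big)dt\,dr\lec\e^2.\]
By Lemma \ref{ss}, the part $r\ge R/2$ of $\Om$ contributes $o(1)$ to $\iint(u_t^2+u_r^2)dt\,dr$. Since $F$ is bounded below, \eqref{cone} and \eqref{Wbd} now yield $E_*/\pi\le2+o(1)$.
\end{proof}

\section{Proof of (R)}\label{all}

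We first show that the potential energy in \eqref{cone} is negligible at {\it every} time.

\begin{lem}\label{pot}
We have $\iint_\Om\Phi(u)\,dt\,dr=o(1)$, uniformly for $t_1\in[\tau,2\tau]$.
\end{lem}

\begin{proof}
Let $\fy_0(t,r)=\pi^{-1}(r^2-(t-t_1)^2)^{-1/2}$ for $|t-t_1|<r$, and $\fy_0=0$ otherwise. Define
\[\mu(r')=\int_{r'}^R\int\fy_0f(u)\,dt\,rdr.\]
Call $r'\le R$ {\it admissible} if $r'\int_{|t-t_1|<2r'}(u_t^2+u_r^2)(t,r')dt\le C_1$. By \eqref{en} and \eqref{R}, we can fix $C_1$ so that $R$ is admissible and every interval $[r,2r]\subset(0,R]$ contains an admissible radius. We claim that, for admissible $r'=e^{-s'}$,
\EQ{\label{mu}|\mu(r')|\lec\e\sqrt{s'}+\sqrt{\log s'}.}

Let $\rho=r'/(s')^3$, and let $\psi_\rho\ge0$ be an even mollifier supported in $(-\rho,\rho)$. Put
\[\fy=\frac1\pi\int_0^\pi\psi_\rho(t-t_1+r\cos\theta)d\theta,\qquad\tilde\fy=\frac1\pi\int_0^\pi\psi_\rho(t-t_1+r\cos\theta)\cos\theta\,d\theta.\]
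Then $\fy$ is the convolution of $\fy_0$ with $\psi_\rho$ in $t$. We have $\Box\fy=0$, $\fy_r=\tilde\fy_t$ and $|\tilde\fy|\le\fy$. For $r\ge r'$, $\fy$ is supported in $|t-t_1|\le2r$, and
\[r\|\fy\|_{L^2_t}^2\lec\log(2r/\rho),\qquad\|\fy-\fy_0\|_{L^1_t}\lec\sqrt{\rho/r}.\]
The Wronskian
\[J(r)=r\int(\fy u_r-\fy_ru)dt=r\int(\fy u_r+\tilde\fy u_t)dt\]
satisfies $J_r=-r\int\fy f(u)dt$. By the Schwarz inequality, $|J(R)|\lec\e\sqrt{s'}$ and $|J(r')|\lec\sqrt{\log s'}$. By \eqref{ptw}, $r^2|f(u)|\lec s^{3/2}$. So replacing $\fy$ by $\fy_0$ in $J(r')-J(R)$ costs at most $C(s')^{3/2}\sqrt{\rho/r'}=C$. This proves \eqref{mu}.

Fix a small $c>0$. Choose admissible radii $r_k=e^{-s_k}$ with $r_0=R$ and $|s_k-(1+c)^ks_0|\le1$. Let $\Om_k=\{|t-t_1|\le r,\ r_{k+1}\le r\le r_k\}$. By \eqref{osc}, if $c$ and $\tau$ are small, then $u$ oscillates by at most $\sqrt{s_k}/2$ on $\Om_k$. Call $k$ {\it active} if $|u|\ge\sqrt{s_k}$ somewhere in $\Om_k$.

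If $k$ is not active, then $\Phi(u)\lec r^{-3/2}$ on $\Om_k$. All such $k$ together contribute $O(R^{1/2})$.

If $k$ is active, then $u$ has one sign on $\Om_k$, and $|u|\ge\sqrt{s_k}/2$ there. So $f(u)$ has one sign, and $\Phi(u)\lec|f(u)|/\sqrt{s_k}$. Since $r\fy_0\ge1/\pi$ for $|t-t_1|<r$, \eqref{mu} gives
\[\iint_{\Om_k}\Phi(u)\,dt\,dr\lec\frac{|\mu(r_{k+1})-\mu(r_k)|}{\sqrt{s_k}}\lec\e+\sqrt{\frac{\log L}L}.\]
Finally, by Hardy's inequality and \eqref{ptw},
\[\int_{s_0}^\I u(t_1,e^{-s})^2\,\frac{ds}{s^2}\lec1.\]
Each active $k$ contributes at least a fixed positive amount to this integral. So the number of active $k$ is bounded.
\end{proof}

For small $t$, define the continuous function
\EQ{\Lambda(t)=\sup_{0<r\le t}\frac{|u(t,r)|}{\sqrt{2\log(1/r)}}.}
The next two lemmas deal with the times at which $\Lambda\ge1-\de$ and $\Lambda\le1-\de$, respectively.

\begin{lem}\label{near}
Let $0<\de\le1/2$ and $\Lambda(t_1)\ge1-\de$. Then $E_*\ge2\pi(1-2\de)-o(1)$. Moreover, there are $S\ge\log(1/t_1)$ and $\iota\in\{\pm1\}$ such that
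\[\|\na(u(t_1)-u_0^*-\iota M_S)\|_{L^2}^2+\|u_t(t_1)-u_1^*\|_{L^2}^2+\frac{\log(1/t_1)}S\le C\de+o(1).\]
Here $o(1)$ refers to $t_1\to0$, and both $C$ and $o(1)$ are independent of $\de$.
\end{lem}

\begin{proof}
Take $\tau=t_1$. After changing the sign of $u$ if necessary, there is $r_*=e^{-S}\le t_1$ with $u(t_1,r_*)\ge(1-\de)\sqrt{2S}$. By \eqref{small}, $r_*<R$. Write $M=M_S$. The derivative of $w_y(r)=u(t_1+yr,r)$ is $u_r+yu_t$. By \eqref{osc} and \eqref{small},
\[\int_0^R\p_rw_y\,M_r\,rdr=\sqrt{2/S}\,\big(w_y(r_*)-w_y(R)\big)\ge2(1-\de)-o(1).\]
Also $\int_0^RM_r^2\,rdr\le2-2L/S$. Expanding the square, and using \eqref{cone} and Lemma \ref{pot}, we get
\[\iint_\Om\big[(u_r+yu_t-M_r)^2+(1-y^2)u_t^2\big]dt\,dr+\frac{2L}S\le\frac{E_*}\pi-2+4\de+o(1).\]
This proves the lower bound on $E_*$. By Proposition \ref{upper}, it also gives
\EQ{\label{box}\iint_\Om\big[u_t^2+(u_r-M_r)^2\big]dt\,dr+L/S\lec\de+o(1).}

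It remains to pass from $\Om$ to the time $t_1$. For dyadic $\rho\le R/4$, consider the rectangle
\[Q_\rho=\{|t-t_1|\le\rho/4,\ 3\rho/4\le r\le9\rho/4\}\subset\Om.\]
Let $Z=u$ if $Q_\rho$ meets $r=r_*$, and $Z=u-M$ otherwise. Then $\Box Z=f(u)$ on $Q_\rho$. So \eqref{AB} holds with $A$ and $B$ formed from $Z$, and with the same source $\sqrt rf(u)$.

By \eqref{osc}, $u$ has bounded oscillation on $Q_\rho$. Hence either $f(u)\ge-C$ on all of $Q_\rho$, or $f(u)\le C$ on all of $Q_\rho$. In both cases $A$ is monotone along $t-r=\text{const}$, up to the other terms in \eqref{AB}. So its value at time $t_1$ is controlled by an earlier and a later value. Precisely, for $\rho\le r\le2\rho$ and $0<\xi<\rho/4$,
\[|A(t_1,r)|\le\sum_\pm|A(t_1\pm\xi,r\pm\xi)|+\frac C\rho\int_{-\rho/4}^{\rho/4}|B(t_1+\xi',r+\xi')|d\xi'+C\rho^{3/2}.\]
The analogous bound holds for $B$. Squaring, averaging in $\xi$ and integrating in $r$, we obtain
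\[\int_\rho^{2\rho}(Z_t^2+Z_r^2)(t_1,r)\,rdr\lec\iint_{Q_\rho}(Z_t^2+Z_r^2)\,dt\,dr+\rho^4.\]
Only boundedly many $Q_\rho$ meet $r=r_*$, and on each of them $M$ contributes $O(1/S)$. Summing over $\rho$ and using \eqref{box} gives the required estimate on $r\le R/2$. On $r\ge R/2$ it follows from Lemmas \ref{ext} and \ref{ss}, since $\int_{R/2}^1M_r^2\,rdr\lec L/S$.
\end{proof}

We recall the Strichartz estimate in two dimensions \cite{GV}, in the form used in \cite{IMM}. If $\Box w=g$ on a time interval $I'$ containing $t'$, then
\EQ{\label{Str}\|w\|_{L^4(I';\dot C^{1/4})}\lec\|\na_{t,x}w(t')\|_{L^2}+\|g\|_{L^1(I';L^2)}.}
The following lemma is a variant of the subcritical estimate of \cite{IMM}.

\begin{lem}\label{far}
For each $0<\de\le1/2$ there is $t_\de>0$ with the following property. If $\Lambda\le1-\de$ on an interval $I'\subset(0,t_\de]$, then $\|f(u)\|_{L^1(I';L^2)}\le C_\de|I'|^\de$.
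\end{lem}

\begin{proof}
For $t\in I'$, the hypothesis and \eqref{sub} give $u^2\le2(1-\de)s+C$ for $r\le1/2$. So $|f(u+z)|\le C_\de r^{-2+\de}$ there, for $|z|\le1$. Let $X(t)=2+\|u(t)\|_{\dot C^{1/4}}$ and $\rho=X^{-4}$. For $r\le\rho$ we have $|u(t,r)-u(t,\rho)|\le1$. Hence $|f(u)|\le C_\de\max(r,\rho)^{-2+\de}$ for $r\le1/2$, while $|f(u)|\lec|u|$ for $r\ge1/2$. It follows that $\|f(u)\|_{L^2}\le C_\de X^{4(1-\de)}$. By \eqref{Str} and H\"older's inequality, on each compact $I''\subset I'$,
\[\|X\|_{L^4(I'')}\le C+C_\de|I''|^\de\|X\|_{L^4(I'')}^{4(1-\de)}.\]
The left side is finite, again by \eqref{Str}. If $t_\de$ is small, a continuity argument bounds it by $2C$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of (R)]
We first claim that $\limsup_{t\to0}\Lambda(t)\ge1$. Otherwise $f(u)\in L^1_tL^2_x$ near $t=0$ by Lemma \ref{far}, so $(u,u_t)$ converges strongly in $H^1\times L^2$. Then $u^2\le s/4+C$ for $r\le1/2$, uniformly in $t$, and $f(u)\in L^\I_tL^3_x$. The fundamental solution of $\Box$ lies in $L^1_tL^{3/2}_x$ on bounded time intervals, and the data at $t_0$ are smooth. So $u$ is bounded near the axis, and hence everywhere, which is a contradiction. By the claim, Lemma \ref{near} and Proposition \ref{upper}, we have $E_*=2\pi$.

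Next we show that $\liminf_{t\to0}\Lambda(t)\ge1$. Suppose that $\Lambda(t_n)\le1-\de_0$ for some $\de_0>0$ and $t_n\to0$. Let $\de\ll\de_0^2$. By the first claim, for large $n$ there is an interval $[a_n,b_n]\ni t_n$, with $a_n>0$ and $b_n\to0$, such that $\Lambda\le1-\de$ on it and $\Lambda=1-\de$ at both ends.

By Lemma \ref{far}, on this interval $u$ differs from a free wave by $o(1)$ in $\dot H^1\times L^2$. The free evolution of $(u_0^*,u_1^*)$ changes by $o(1)$ over the time $l=b_n-a_n$. Let $S$ and $\iota$ be given by Lemma \ref{near} at $a_n$. Then, for $0\le t\le l$,
\EQ{\label{free}(u,u_t)(a_n+t)=(u_0^*,u_1^*)+\iota\big(\cos(t|\na|)M_S,\,-|\na|\sin(t|\na|)M_S\big)+O(\sqrt\de)+o(1)}
in $\dot H^1\times L^2$. Lemma \ref{near} at $b_n$ therefore gives
\[\||\na|\sin(l|\na|)M_S\|_{L^2}^2\lec\de+o(1).\]

The distribution $\De M_S$ is carried by the circles of radii $e^{-S}$ and $1$. So, in terms of $\omega=|\xi|$ and the Bessel function $J_0$, the measure $|\xi|^2|\widehat{M_S}|^2d\xi$ is a fixed multiple of
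\[S^{-1}\big(J_0(e^{-S}\omega)-J_0(\omega)\big)^2\,d\omega/\omega.\]
This differs from $S^{-1}1_{[1,e^S]}d\omega/\omega$ by $O(1/S)$ in total variation. For $0\le t\le l\le1$ we have
\[\int_1^{e^S}(1-\cos t\omega)^2\frac{d\omega}\omega\lec1+\log_+(le^S)\lec1+\int_1^{e^S}\sin^2(l\omega)\frac{d\omega}\omega.\]
Hence $\|\na(\cos(t|\na|)-1)M_S\|_{L^2}^2\lec\de+o(1)$ for $0\le t\le l$. By \eqref{free},
\[\|\na(u(t_n)-u_0^*-\iota M_S)\|_{L^2}\lec\sqrt\de+o(1).\]
We evaluate at $r=e^{-S}\le a_n\le t_n$, where $u_0^*=o(\sqrt S)$. By the Schwarz inequality, $\Lambda(t_n)\ge1-C\sqrt\de-o(1)$. This contradicts the choice of $\de$.

We may now apply Lemma \ref{near} at every small $t$, with $\de=\de(t)\to0$. Since $u\to u_0^*$ and $M_{S(t)}\to0$ in $L^2$, this gives \eqref{res} with a sign $\iota(t)$, together with $S(t)/\log(1/t)\to\I$. Finally, $\|\na(M_S+M_{S'})\|_{L^2}^2\ge8\pi$ for all $S,S'$, and $u$ is continuous in $H^1$. Hence $\iota(t)$ is locally constant for small $t$, and so it is constant there.
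\end{proof}

\end{document}
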